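\documentclass[oneside,a4paper,leqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Almost Riemannian submersions and $C^0$-smoothing]{Almost Riemannian submersions, and $C^0$-smoothing for manifolds with local bounded Ricci covering geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

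\begin{abstract}
A manifold with local bounded Ricci covering geometry is known to fiber over any nearby manifold of bounded geometry. We prove that the bundle map can be chosen to be an almost Riemannian submersion for the given metric, as in Fukaya's theorem, and that Fukaya's bound on the second fundamental form of the fibers cannot be kept. The main step is a smoothing theorem: if $\Ric\ge-\delta$ and the local rewinding volume is within $\delta$ of maximal, then, however collapsed the manifold is, its metric is $e^{C(n)\delta}$-bi-Lipschitz to one whose sectional curvature is bounded in terms of $n$ and $\delta$.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

The theory of collapsing with bounded sectional curvature begins with Fukaya's fibration theorem. Below, manifolds are connected and have no boundary, GHA stands for Gromov-Hausdorff approximation, and $\Psi(\delta|\cdots)$ tends to $0$ with $\delta$ when the other parameters are fixed.

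\begin{theorem}[\cite{Fu1}, \cite{CFG}]\label{Fukaya}
Let $M^n$ and $N^k$ be compact, with $|\sec_M|\le1$, $|\sec_N|\le1$, $\inj_N\ge i_0$ and $d_{GH}(M,N)\le\delta\le\delta(n,i_0)$. Write $\Psi=\Psi(\delta|n,i_0)$. There is a smooth fiber bundle $f:M\to N$ such that:

(\ref{Fukaya}.1) $f$ is a $\Psi$-GHA.

(\ref{Fukaya}.2) $f$ is a $\Psi$-Riemannian submersion: $e^{-\Psi}|\xi|\le|df(\xi)|\le e^{\Psi}|\xi|$ for all $\xi$ orthogonal to a fiber.

(\ref{Fukaya}.3) The fibers have uniformly bounded second fundamental form.
\end{theorem}

Under a lower Ricci bound alone there may be no fibration (\cite{An}). Rong proposed to assume in addition a lower bound on the \emph{local rewinding volume} $\widetilde{\vol}(B_r(x))$. This is the volume of the $r$-ball about a lift of $x$ in the universal cover of $B_r(x)$. In this setting H. Huang \cite[Theorem 0.3]{Hu} constructed a smooth fiber bundle satisfying (\ref{Fukaya}.1). Rong \cite{Ro} showed that the fibers are infra-nilmanifolds and the structure group is affine. The theorem has since been extended to a generalized Reifenberg condition \cite{HH}, to RCD spaces \cite{Wa1}, and to singular limits \cite{Wa2}.

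These results do not give (\ref{Fukaya}.2). The harmonic maps used in \cite{Hu}, \cite{HH} are non-degenerate, but their differentials have no uniform lower bound. The Ricci flow used in \cite{HKRX} controls distances only in a bi-H\"older sense. Property (\ref{Fukaya}.2) has been obtained under further hypotheses, such as an upper Ricci bound (\cite{DWY}, \cite{JKX}). Our main result is that no further hypothesis is needed.

\begin{theorem}\label{Main}
For $n,i_0,v>0$ there is $\delta(n,i_0,v)>0$ with the following property. Let $M^n$ and $N^k$, $k\le n$, be compact, with
$$\Ric_M\ge-(n-1),\qquad \widetilde{\vol}(B_1(x))\ge v\quad\text{for all }x\in M,$$
$$|\sec_N|\le1,\qquad \inj_N\ge i_0,\qquad d_{GH}(M,N)\le\delta\le\delta(n,i_0,v).$$
Write $\Psi=\Psi(\delta|n,i_0,v)$. There is a smooth fiber bundle $f:M\to N$ such that:

(\ref{Main}.1) $f$ is a $\Psi$-GHA.

(\ref{Main}.2) $f$ is a $\Psi$-Riemannian submersion for the given metrics of $M$ and $N$.

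(\ref{Main}.3) The fibers have intrinsic diameter at most $\Psi$. They are diffeomorphic to an infra-nilmanifold, and the structure group is affine.
\end{theorem}

The remaining conclusion of Theorem \ref{Fukaya} is false in this generality.

\begin{proposition}\label{Example}
There are $3$-manifolds $M_j$ converging to a flat $2$-torus $N$, with $\Ric\ge-2$ and $\widetilde{\vol}(B_1(x))\ge1$, such that the following holds. For any smooth fiber bundles $f_j:M_j\to N$ which are $\epsilon_j$-GHAs with $\epsilon_j\to0$, the maximal curvature of the fibers tends to infinity.
\end{proposition}

Theorem \ref{Main} comes from our second result, which involves no limit space. Let $\omega_n$ be the volume of the unit ball of $\R^n$.

\begin{theorem}\label{Smoothing}
There are positive constants $\delta_0,r_0,C,C_0,C_1,\dots$, depending only on $n$, with the following property. Let $(M^n,g)$ be compact, $0<\delta\le\delta_0$, and
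\begin{equation}\label{hyp}
\Ric\ge-\delta g,\qquad\widetilde{\vol}(B_1(x))\ge(1-\delta)\omega_n\quad\text{for all }x\in M.
\end{equation}
For every $0<r\le r_0$ there is a smooth metric $g_r$ on $M$, invariant under all isometries of $g$, such that
$$e^{-C(\delta+r^{1/4})}g\le g_r\le e^{C(\delta+r^{1/4})}g,\qquad|\nabla^j\Rm(g_r)|\le C_jr^{-2-j}\quad(j\ge0).$$
\end{theorem}

\begin{remark}
For $r=\delta^4$ the distortion is $e^{C\delta}$. This order is optimal. Round off, at a scale tending to $0$, a large convex polyhedron whose vertices are far apart and have angle defect at most $2\pi\delta$, with equality at one vertex. Comparing areas of small balls at that vertex shows that metrics of uniformly bounded curvature have distortion at least $e^{c\delta}$. We do not claim that the exponent $1/4$ is optimal, and we obtain no rate for $\Psi$ in Theorem \ref{Main}.
\end{remark}

Theorem \ref{Smoothing} also treats singular limits.

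\begin{corollary}\label{Singular}
Let compact $n$-manifolds $M_i$ satisfy (\ref{hyp}) with a fixed $\delta\le\delta_0$, and converge to a compact space $X$. Then $X$ is $e^{C\delta}$-bi-Lipschitz to a limit of $n$-manifolds with uniformly bounded sectional curvature. For large $i$ there are singular fibrations $f_i:M_i\to X$ which are $\epsilon_i$-GHAs, $\epsilon_i\to0$, whose fibers are diffeomorphic to infra-nilmanifolds, and which satisfy
$$B_{e^{-C\delta}s}(f_i(x))\subset f_i(B_s(x))\subset B_{e^{C\delta}s}(f_i(x))\qquad(x\in M_i,\ s>0).$$
\end{corollary}

\begin{remark}
By volume convergence, (\ref{hyp}) is equivalent, up to scaling and a change of $\delta$, to the local rewinding Reifenberg condition. A singular fibration under this condition was conjectured in \cite[Remark 0.6]{Hu} and \cite[Conjecture 0.6]{Ro}. J. Wang \cite{Wa2} constructed a topological one, and reports that Cheng, Xu and Zhang have treated the Riemannian case by Ricci flow. What Corollary \ref{Singular} adds is the Lipschitz and co-Lipschitz control. Earlier $C^0$-smoothing theorems for collapsed manifolds assume more, for example an upper Ricci bound, a harmonic norm bound or an injectivity radius bound on local covers (\cite{DWY}, \cite{PWY}, \cite{HZ}).
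\end{remark}

\begin{remark}
Our concern is the collapsed case. Without collapsing, the question of Cheeger and Colding \cite{CC2} on bi-Lipschitz charts at regular points was answered in \cite{OAI}, with a constant $L_n$; see also \cite{BL}. That work corrects harmonic coordinates in their space of values, using a two-point bound on their Bochner mass. Our Proposition \ref{TwoPoint} is a bound of the same type, and our correction also takes place in the space of values. Neither is deduced from \cite{OAI}. The use of square-summable errors goes back to bi-Lipschitz Reifenberg theory (\cite{DT}).
\end{remark}

We outline the proof of Theorem \ref{Smoothing}. Bi-Lipschitz charts of the local covers do not suffice. They are not equivariant, the number of sheets is unbounded, and the differentials of two charts may rotate against each other. We therefore solve a \emph{linear} problem, whose solutions can be averaged. On a local cover, the Gram matrix of harmonic coordinates, averaged at scale $\sqrt t$, defines a path of metrics $\gamma_t$ starting at $g$. We find vector fields $X_t$ with
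$$|t\partial_t\gamma_t+\cL_{X_t}\gamma_t|\le CD_{\sqrt t}.$$
Here $D_r$ comes from Colding's monotonicity formula for the Green function \cite{Co2}, and $\int D_r\,dr/r$ is small at every point. It is essential that the error is $D$ rather than $\sqrt D$; this comes from the identity (\ref{key}). The Ricci flow supplies a smooth background at each scale, in which the local solutions are averaged over all sheets. The flow of the averaged field pulls the smooth metric back to one close to $g$.

Section 1 collects facts on harmonic coordinates, and Section 2 constructs the background. Section 3 proves the two-point estimate, and Section 4 solves the linear problem. Theorem \ref{Smoothing} is proved in Section 5, and the other results in Section 6.

\section{Preliminary}

In Sections 1--5, $(M,g)$ satisfies (\ref{hyp}), and $n\ge3$ until the end of Section 5. We multiply $g$ by a constant, so that the volume condition holds for balls of radius $1000$.

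We write $a\lesssim b$ or $a=O(b)$ for $|a|\le Cb$. The constant depends only on $n$, on the order of the derivatives involved, and on a radius $L$ if one has been fixed. Now $\Psi=\Psi(\delta,r_0|n)$ tends to $0$ as $\delta,r_0\to0$, and may depend on constants fixed beforehand. We decrease $\delta_0$ and $r_0$ finitely many times. We use freely the Sobolev, Poincar\'e and mean value inequalities, the Cheng-Yau gradient estimate, and the cut-off functions with bounded Laplacian of \cite{CC1}.

\subsection{Charts and the transformation theorem}

For $p\in M$, let $\pi:(U,o)\to(B_{1000}(p),p)$ be the universal cover. For $u:B_{200}(o)\to\R^n$ put
$$u_\xi=\ip{\xi}{u},\qquad a=(\ip{\nabla u^i}{\nabla u^j}),\qquad A_r(x)=\fint_{B_r(x)}a.$$
We regard symmetric matrices as quadratic forms. The next statement combines almost volume rigidity \cite{Co1}, harmonic almost splitting maps \cite{CC1}, and the transformation and canonical Reifenberg theorems \cite[Section 7]{CJN}. All of these are local.

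\begin{theorem}\label{Chart}
There is a harmonic map $u:B_{200}(o)\to\R^n$ with $u(o)=0$ such that, for $x\in B_{20}(o)$ and $r\le20$:

(\ref{Chart}.1) $u$ is a $\Psi$-GHA to $B_{200}(0)$, and maps $B_{100}(o)$ diffeomorphically onto an open set containing $B_{90}(0)$. Also $|A_1(x)-I|\le\Psi$.

(\ref{Chart}.2) $e^{-\Psi}A_r(x)\le A_s(x)\le e^\Psi A_r(x)$ for $r/2\le s\le r$.

(\ref{Chart}.3) Fix $L$, and suppose $Lr\le40$. On $(B_{Lr}(x),r^{-2}g)$ the map
$$u_{x,r}=r^{-1}A_r(x)^{-1/2}(u-u(x))$$
is a $\Psi$-GHA to $B_L(0)$. Its differential has norm at most $1+\Psi$, and its Gram matrix is $\Psi$-close to $I$ in the mean.
\end{theorem}

We call $(U,o,u)$ a \emph{chart}, and restrict $u$ to $B_{100}(o)$. To \emph{normalize at $(x,r)$} is to replace $g$ by $r^{-2}g$, $u$ by $u_{x,r}$, and time $t$ by $t/r^2$. Then $B_s$ denotes the $s$-ball about $x$ in the new metric. By (\ref{Chart}.2),
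\begin{equation}\label{slow}
(s/r)^{-\Psi}A_r(x)\lesssim A_s(x)\lesssim(s/r)^\Psi A_r(x)\qquad(r\le s\le20).
\end{equation}
With (\ref{Chart}.3) at scale $d(x,y)$, this shows that $|u_{x,r}(y)|\le L$ implies $d(x,y)\le(L+1)r$, for $r\lesssim r_0$.

\begin{lemma}\label{Sheets}
Suppose that $x\in B_{10}(o)$ and $x'\in B_{10}(o')$, in two charts, lie over the same point of $M$. Then there is a Riemannian isometry $B_{30}(x)\to B_{30}(x')$ covering the identity of $M$. Moreover $\vol(B_s(x))=(1+O(\delta))\omega_ns^n$ for $s\le30$.
\end{lemma}

\begin{proof}
The set $u^{-1}(B_{50}(0))$ is simply connected and contains $B_{30}(x)$, so $\pi$ lifts on it to $U'$. The same holds with the charts exchanged, and the two lifts are inverse to each other. For the volume, take $o'=x'$ and use the Bishop-Gromov inequality.
\end{proof}

\subsection{A decay lemma}

For $x\in B_{10}(o)$, let $\cG$ be the Dirichlet Green function of $B_{10}(x)$, with $-\Delta\cG(\cdot,z)=c_n\delta_z$, $c_n=n(n-2)\omega_n$. The standard bounds are $\cG(y,z)\lesssim d(y,z)^{2-n}$ and, for $y\in B_5(x)$,
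$$|\nabla_y\cG(y,z)|\lesssim d(y,z)^{1-n},\qquad \cG(y,x)\gtrsim d(y,x)^{2-n}.$$
For a function $h$ put
$$e_0(h;r)=\inf_{c\in\R}\fint_{B_r(x)}|h-c|,\qquad e_1(h;r)=\frac1r\inf_{\ell\text{ affine}}\fint_{B_r(x)}|h-\ell\circ u|.$$

\begin{lemma}\label{Decay}
If $h,\Delta h\in L^1(B_R(x))$ and $r\le R\le1$, then for $j=0,1$,
$$e_j(h;r)\lesssim\Big(\frac rR\Big)^{3/4}e_j(h;R)+\int_r^R\Big(\frac rs\Big)^{3/4}\Big(s^{2-j}\fint_{B_s(x)}|\Delta h|\Big)\frac{ds}s.$$
\end{lemma}

\begin{proof}
If $h$ is harmonic on $B_{s/2}(x)$ and $\kappa$ is small, then $e_j(h;\kappa s)\le(C\kappa+\Psi)e_j(h;s/2)$. For $j=0$ this is the gradient estimate. For $j=1$ it follows by compactness from Taylor's theorem. Indeed, as $\delta\to0$, the maps $u_{x,s}$ converge to Euclidean coordinates and bounded harmonic functions subconverge to harmonic functions. Fix $\kappa=\kappa(n)$ small. For general $h$, subtract the Green potential of $\Delta h|_{B_{s/2}(x)}$ to get
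$$e_j(h;\kappa s)\le\kappa^{3/4}e_j(h;s)+Cs^{2-j}\fint_{B_{s/2}(x)}|\Delta h|.$$
Now iterate.
\end{proof}

\subsection{The Bochner form}

Put $\beta(h)=|\nabla^2h|^2+(\Ric+\delta g)(\nabla h,\nabla h)$. This is a non-negative quadratic form in $h$. Integrating Bochner's formula against a cut-off function gives
\begin{equation}\label{Bochner}
\fint_{B_s}\beta(h)\lesssim\fint_{B_{2s}}\big(|\Delta h|^2+s^{-2}|\nabla h|^2\big).
\end{equation}
For $x\in B_{10}(o)$ and $r\le1$ define quadratic forms in $\xi\in\R^n$ by
$$S_r(x;\xi)=r^2\fint_{B_r(x)}\beta(u_\xi),\qquad H_r(x;\xi)=r^{1/2}|\xi|^2+\int_r^1\Big(\frac rs\Big)^{1/2}S_s(x;\xi)\frac{ds}s.$$
Since $\frac12\Delta a(\xi)=\beta(u_\xi)-\delta a(\xi)$, (\ref{Chart}.3) gives $S_r\le\Psi A_r$. It follows that
\begin{equation}\label{Hprop}
S_r\lesssim H_r,\qquad H_s\le(s/r)^{1/2}H_r\ \ (r\le s\le1),\qquad H_r\le\Psi A_r\ \ (r\lesssim r_0).
\end{equation}
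The form $H_r(x;\cdot)$ changes by a bounded factor if $r$ does, or if $x$ moves by $O(r)$. Lemma \ref{Decay}, with $j=0$ and $h=a(\xi)$, gives
\begin{equation}\label{osc}
\fint_{B_r(x)}|(a-A_r(x))(\xi)|\lesssim H_r(x;\xi).
\end{equation}
By polarization, the bilinear version of (\ref{osc}) holds with $\sqrt{H_r(\xi)H_r(\zeta)}$ on the right.

After normalizing at $(x,r)$ we write
$$H(\xi)=H_r(x;A_r(x)^{-1/2}\xi),\qquad\bar S_s(\xi)=S_{sr}(x;A_r(x)^{-1/2}\xi).$$
Thus $H(\xi)\le\Psi|\xi|^2$ when $r\le r_0$.

\section{Local rewinding volume and the Ricci flow}

When the global universal cover is almost Euclidean at small scales, the existence of the flow below follows from Perelman's pseudo-locality, as in \cite{HKRX}. Our covers are incomplete, so we give a direct proof, by a degree argument in the spirit of \cite{Co1}.

\begin{lemma}\label{Flow}
The Ricci flow $g(t)$ with $g(0)=g$ exists on $[0,r_0^2]$, and $|\Rm|\le\Psi/t$. Lift it to a chart, and normalize at $(x,r)$ with $x\in B_{10}(o)$ and $r\le r_0$. On the ball of radius $10$ in $T_xU$, the exponential map of $g(1)$ is injective, and $u\circ\exp_x$ is uniformly $\Psi$-close to a linear isometry.
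\end{lemma}

\begin{proof}
Let $[0,t_1)$ be the largest subinterval of $[0,2r_0^2)$ on which the flow exists and $|\Rm|\le1/t$. We prove the assertions for $r^2<t_1$. They improve the curvature bound, and so force $t_1=2r_0^2$. The maximum principle on $M$ gives the scalar curvature bound $R\ge-n\delta$.

Normalize at $(x,r)$, with $x\in B_{11}(o)$, and take $L$ large. In this proof $C$ is independent of $L$. We write $\theta$ for quantities that become arbitrarily small when first $L$ is large and then $\delta,r_0$ are small. Put $\square=\partial_t-\Delta$. By \cite[Lemma 8.3]{Pe} and the shrinking balls lemma \cite{ST},
$$B_{g(t)}(y,s)\subset B_{g(0)}(y,s+C\sqrt t),$$
and $\square d_t(y,\cdot)\ge-Ct^{-1/2}$ in the barrier sense where $d_t\ge\sqrt t$.

\emph{Step 1.} On a smooth domain between $B_{8L}$ and $B_{9L}$, solve $\square v=0$ with initial and boundary values $u$. Then $|v|\le10L$. For $|\xi|=1$,
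$$\square v_\xi^2=-2|\nabla v_\xi|^2,\qquad\square|\nabla v_\xi|^2=-2|\nabla^2v_\xi|^2.$$
For $y\in B_{4L}$ let $\eta=\eta_0((d_t(y,\cdot)+C\sqrt t)/L)$, where $\eta_0$ decreases from $1$ to $0$ on $[\frac12,1]$. Then $|\nabla\eta|^2\le CL^{-2}$ and $\square\eta\le CL^{-2}$, so
$$\square(\eta^2|\nabla v_\xi|^2)\le C'L^{-2}|\nabla v_\xi|^2.$$
The maximum principle for $\eta^2|\nabla v_\xi|^2+C'L^{-2}v_\xi^2$ gives $|\nabla v_\xi|\le C$ on $B_{4L}\times[0,1]$. Inserting this in the last display gives $|\nabla v_\xi|\le1+\theta$ on $B_{2L}\times[0,1]$. Shi's estimates \cite{Sh} and interior parabolic estimates now give, on this set,
\begin{equation}\label{vbounds}
|\nabla^jv|\le C_jt^{(1-j)/2}\quad(j\ge1),\qquad|v-u|\le C\sqrt t.
\end{equation}

\emph{Step 2.} Orient $W=u^{-1}(B_{3L/2}(0))\subset B_{2L}$ by $u$. Let $J$ be the Jacobian of $v(\cdot,t)$, and $\tilde a$ its Gram matrix, for $g(t)$. By (\ref{vbounds}), $v(\cdot,t)|_W$ has degree one over $B_L(0)$. Hence $\int_WF(v)J\,d\vol_t=\int_{\R^n}F$ for $F$ supported in $B_L(0)$.

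Let $\omega\ge0$ be $\exp(-\sqrt{1+|z|^2})$, cut off between the radii $L-1$ and $L$, so that $|\nabla^2\omega|\le C\omega+Ce^{-L}$. Put
$$m(t)=\int_W\omega(v)(1-J)\,d\vol_t=\int_W\omega(v)\,d\vol_t-\int_{\R^n}\omega.$$
Differentiate the last expression, integrate by parts, and use $\int_{\R^n}\Delta\omega=0$:
$$m'=-\int_W\omega_{ij}(v)(\tilde a^{ij}-J\delta^{ij})\,d\vol_t-\int_WR\,\omega(v)\,d\vol_t.$$
The singular values of $dv$ are at most $1+\theta$. Therefore $|\tilde a-I|+|\tilde a-JI|\le C(1-J+\theta)$ and $m\ge-\theta$. Also $\vol_t(W)\le CL^n$. Thus $m'\le C|m|+\theta$. Since $m(0)\le\theta$, we get $m\le\theta$, that is,
\begin{equation}\label{meanI}
\int_W\omega(v)|\tilde a-I|\,d\vol_t\le\theta\qquad(0\le t\le1).
\end{equation}

\emph{Step 3.} Suppose that the unit ball of $g(1)$ at $x$ has volume at least $\omega_n/2$. Then (\ref{meanI}), volume comparison, (\ref{vbounds}) and interpolation show that $\tilde a(\cdot,1)$ is $\theta$-close to $I$ in $C^3$ on $B_{g(1)}(x,15)$. In the local coordinates $v$, the matrix $\tilde a$ is the inverse of the metric. So $|\Rm|+|\nabla^2v|\le\theta$ there. Hence $v\circ\exp_x$ is $C^1$-close to a linear isometry on the ball of radius $10$. In particular $\exp_x$ is injective there, and the unit ball has volume at least $3\omega_n/4$.

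Before normalization, $r^{-n}\vol_{g(r^2)}B_{g(r^2)}(x,r)$ is continuous in $r$ and tends to $\omega_n$ as $r\to0$. We have shown that it never equals $\omega_n/2$. So the supposition of Step 3 always holds.

Finally let $x\in B_{10}(o)$ and fix $\tau>0$. The same argument applies at each point of $B_{g(1)}(x,10)$ and each time in $[\tau,1]$, and gives $|\nabla^2v|\le\theta$ there. So $|v(\cdot,1)-u|\le C\sqrt\tau+\theta$ on this ball. As $\tau$ is arbitrary, the lemma follows.
\end{proof}

Fix a smooth radial function $\phi\ge0$ on $\R^n$, supported in the unit ball, with $\phi(0)>0$ and $\int\phi=1$. On $M$ and in the charts define
$$\cM_tF(x)=\int_{T_x}F\big(\exp^{g(t)}_x(\sqrt t\,\zeta)\big)\phi(\zeta)\,d\zeta,\qquad\hat u_t=\cM_tu.$$
The operator $\cM_t$ commutes with the isometries of Lemma \ref{Sheets} and with summation over the fibers of $\pi$. By Lemma \ref{Flow} and Shi's estimates, its kernel in a chart is smooth at scale $\sqrt t$. Thus, after normalizing at $(x,r)$, we have at $(x,1)$
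\begin{equation}\label{moll}
|\nabla^j\partial_t^l\cM_tF|\lesssim\sup_{B_C}|F|,\qquad|\hat u-u|\le\Psi,\qquad d\hat u\text{ is $\Psi$-close to an isometry}.
\end{equation}
Here derivatives and norms are those of $g(1)$. The last two assertions follow from Lemma \ref{Flow} and interpolation.

\section{Green functions and a two-point estimate}

The purpose of this section is the following estimate.

\begin{proposition}\label{TwoPoint}
There are Borel functions $D_r(x)\ge r^{1/4}$, for $x\in B_{10}(o)$ and $r\le1$, with $D_s\le\max(s/r,r/s)^{1/4}D_r$, such that:

(\ref{TwoPoint}.1) $\int_0^rD_s(x)\,ds/s\lesssim\delta+r^{1/4}$.

(\ref{TwoPoint}.2) If $x,y\in B_{10}(o)$, $r\le r_0$ and $d(x,y)\le10r$, then, after normalizing at $(x,r)$,
$$H(u(y))\lesssim D_r(x)+D_r(y).$$
\end{proposition}

Fix $x$ and write $d=d(x,\cdot)$. As in \cite{Co2}, put
$$G=\cG(\cdot,x)+10^{2-n},\quad b=G^{\frac1{2-n}},\quad\rho=\tfrac12b^2,\quad q=|\nabla b|^2,\quad Q=\nabla^2\rho-qg,$$
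$$\mu=|Q|^2+(\Ric+\delta g)(\nabla\rho,\nabla\rho)\ge0.$$
On $B_5(x)$, $b$ is comparable to $d$ and $q\lesssim1$. Since $g$ is smooth, $q\to1$ and $d|\nabla q|\to0$ at $x$, and $\nabla^2\rho$ is bounded near $x$. Away from $x$, harmonicity of $G$ and Bochner's formula give
\begin{equation}\label{Colding}
\Delta\rho=nq,\qquad|\nabla\rho|^2=2\rho q,\qquad\Delta(qG)=2b^{-n}(\mu-\delta|\nabla\rho|^2).
\end{equation}
We define
$$D_r(x)=r^{1/4}+\int_{B_2(x)}\min(d/r,r/d)^{1/4}\,d^{-n}\mu.$$
Then $\fint_{B_r(x)}\mu\lesssim D_r(x)$. The first part of the next lemma gives (\ref{TwoPoint}.1).

\begin{lemma}\label{Green}
We have $\int_{B_2(x)}d^{-n}\mu\lesssim\delta$, and $r\fint_{B_r(x)}|\nabla q|\lesssim D_r(x)$ for $r\le1$.
\end{lemma}

\begin{proof}
By Laplacian comparison, $\nu=\Delta d^{2-n}+c_n\delta_x$ is a measure with $\nu\ge-C\delta d^{2-n}$. Test it against a radial cut-off function, and use the volume estimate of Lemma \ref{Sheets}. This gives $|\nu|(B_{10}(x))\lesssim\delta$. Now $G-d^{2-n}$ is the Green potential of $\nu$. So its $W^{1,1}(B_3(x))$-norm is $O(\delta)$, and
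$$\int_{B_3(x)\setminus B_2(x)}|q-1|\lesssim\delta.$$
Integrate $\Delta((q-1)G)$ against a cut-off function equal to $1$ on $B_2(x)$ and supported in $B_3(x)$. The pole contributes nothing, and (\ref{Colding}) gives the first estimate.

Let $F$ be the right side of the last identity in (\ref{Colding}). On $B_2(x)$,
$$q(y)-1=\frac{h(y)}{G(y)}-\frac1{c_n}\int_{B_2(x)}\frac{\cG(y,z)}{G(y)}F(z)\,dz,$$
where $h$ is harmonic and $|h|+|\nabla h|\lesssim1$ on $B_1(x)$. On the annulus $\Omega_s=\{s/2<d<s\}$, $s\le1$, we claim
$$s\fint_{\Omega_s}\Big|\nabla_y\frac{\cG(y,z)}{G(y)}\Big|\,dy\lesssim\min\Big(\frac{d(z)}s,\frac s{d(z)}\Big)+s.$$
For $d(z)\ge s/4$ this follows from the bounds on $\cG$. For $d(z)<s/4$, note that $\cG(y,z)-\cG(y,x)$ is harmonic in $y$ and is $O(d(z)s^{1-n})$ near $\Omega_s$. Also $\cG(y,x)/G=1-10^{2-n}/G$, and $s|\nabla(1/G)|\lesssim s$. This proves the claim.

Since $|F|\lesssim d^{-n}\mu+\delta d^{2-n}$, we get $s\fint_{\Omega_s}|\nabla q|\lesssim D_s(x)$. Sum over $s=2^{-j}r$.
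\end{proof}

Let $q_r$ be the mean of $q$ on $B_r(x)$. By the Poincar\'e inequality, $\fint_{B_r(x)}|q-q_r|\lesssim D_r$. Summing over scales gives $|q_r-1|\le\Psi$ for $r\le r_0$. Normalize at $(x,r)$, and put
$$\bar\rho=\rho/(r^2q_r),\qquad Z=\nabla\bar\rho,\qquad D=D_r(x).$$
We keep writing $\delta$ for the rescaled curvature bound, which is at most $D$. Since $q$ is bounded, for fixed $L$ we have
\begin{equation}\label{cone}
\int_{B_L}\big(|\nabla^2\bar\rho-g|^2+(\Ric+\delta g)(Z,Z)+|q/q_r-1|\big)\lesssim D.
\end{equation}
Put $\varphi(\tau)=(1-\tau)_+^5$. Green's formula on the level sets of $G$ gives the mean value property
\begin{equation}\label{mean}
\int\varphi'(\bar\rho)\,q\,u=0,
\end{equation}
because $u(x)=0$. The proof of (\ref{TwoPoint}.2) rests on a technical lemma.

\begin{lemma}\label{Euler}
Normalize at $(x,r)$, $r\le r_0$. There is a matrix $T$ such that, for all $\xi\in\R^n$ and fixed $L$:

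(\ref{Euler}.1) $\|Zu_\xi-u_\xi-u_{T\xi}\|_{L^1(B_L)}\lesssim E(\xi):=\sqrt{DH(\xi)}+D|\xi|$.

(\ref{Euler}.2) $|T\xi|+|T^*\xi|\lesssim\sqrt{H(\xi)}+\sqrt D\,|\xi|$.

(\ref{Euler}.3) $H(\xi)\lesssim\bar S_1(\xi)+D|\xi|^2$.
\end{lemma}

\begin{proof}[Proof of (\ref{TwoPoint}.2), assuming Lemma \ref{Euler}]
Put $e^2=D_r(x)+D_r(y)$. Fix $L=L(n)\ge2$ such that $\varphi(\bar\rho_x)$ is supported in $B_L$. By (\ref{cone}), $F=\bar\rho_x-\bar\rho_y$ satisfies $\int_{B_{4L}}\beta(F)\lesssim e^2$. Let $F_0$ be the harmonic function on $B_{4L}$ with the boundary values of $F$. Since $\|\Delta F\|_{L^2}\lesssim e$, the energy estimate and (\ref{Bochner}) give
$$\|\nabla(F-F_0)\|_{L^2(B_{4L})}\lesssim e,\qquad\int_{B_{2L}}\beta(F_0)\lesssim e^2.$$
Choose $\xi$ so that $h=F_0-u_\xi$ satisfies $\fint_{B_1}\ip{\nabla h}{\nabla u^j}=0$ for all $j$. Then $|\xi|\lesssim1$. Put $m=\|\nabla h\|_{L^2(B_{2L})}$, so that $\sup_{B_2}|\nabla h|\lesssim m$.

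\emph{Step 1: $m^2\lesssim e^2+H(\xi)$.} Let $m'=\|\nabla^2h\|_{L^2(B_{2L})}\lesssim e+\sqrt{H(\xi)}$. By the Poincar\'e inequality,
$$\|\ip{\nabla h}{\nabla u^j}\|_{L^2(B_1)}\lesssim m'+\Psi m.$$
Outside a subset of $B_1$ of volume $\Psi$ we have $a\ge I/2$, and there these products control $|\nabla h|$. So $\|\nabla h\|_{L^2(B_1)}\lesssim m'+\Psi m$. The Poincar\'e inequality for $|\nabla h|$ on $B_{2L}$ gives $m\lesssim m'+\Psi m$, as required.

\emph{Step 2: $H(\xi)\lesssim e^2$.} Let $\kappa$ be small. By Lemma \ref{Decay} and the gradient estimate, $h=u_\zeta+h'$, where $|\nabla h'|\lesssim\kappa^{3/4}m$ and $|\nabla u_\zeta|\lesssim m$ on $B_{2\kappa}$. By (\ref{Bochner}) and $S_r\le\Psi A_r$,
$$\kappa^2\fint_{B_\kappa}\beta(h)\lesssim(\kappa^{3/2}+\Psi)m^2.$$
Step 1 then gives $\bar S_\kappa(\xi)\le C(\kappa)e^2+C(\kappa^{3/2}+\Psi)H(\xi)$. Use (\ref{Hprop}), and (\ref{Euler}.3) at scale $\kappa r$:
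$$H(\xi)\le C\kappa^{-1/2}\bar S_\kappa(\xi)+C(\kappa)e^2\le C(\kappa)e^2+C(\kappa+\kappa^{-1/2}\Psi)H(\xi).$$
For $\kappa=\kappa(n)$ small the last term is absorbed. Hence $H(\xi)\lesssim e^2$, and $m\lesssim e$.

\emph{Step 3: comparison of $\xi$ with $z=u(y)$.} In the present coordinates, (\ref{Euler}.1) at $y$ says that
$$Z_yu_\zeta=\ip{\zeta+T'\zeta}{u-z}+O(e|\zeta|)\quad\text{in }L^1(B_L).$$
Here $T'=A^{-1/2}T_yA^{1/2}$, and $A$ is the mean of $a$ on $B_1(y)$. By (\ref{osc}), $|A^{-1}z-z|\lesssim\sqrt{H(z)}$. So (\ref{Euler}.2) at $y$ gives $|T'^*z|\lesssim\sqrt{H(z)}+e$.

Average $\ip{\nabla F}{\nabla u_\zeta}=Z_xu_\zeta-Z_yu_\zeta$ with the weight $-\varphi'(\bar\rho_x)q_x$. By (\ref{mean}) and (\ref{Euler}.1), the result is $\ip{\zeta+T'\zeta}z+O(e|\zeta|)$. By Step 2 and (\ref{osc}), it is also $\ip\zeta\xi+O(e|\zeta|)$. Therefore $|z-\xi|\lesssim\sqrt{H(z)}+e$, and
$$\sqrt{H(z)}\le\sqrt{H(\xi)}+\Psi|z-\xi|\lesssim e+\Psi\sqrt{H(z)}.\qedhere$$
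\end{proof}

\begin{proof}[Proof of Lemma \ref{Euler}]
\emph{Proof of (\ref{Euler}.1).} Before normalization,
$$\Delta\ip{\nabla\rho}{\nabla u_\xi}=2\ip Q{\nabla^2u_\xi}+2\Ric(\nabla\rho,\nabla u_\xi)+n\ip{\nabla q}{\nabla u_\xi}.$$
This holds across $x$, since $\ip{\nabla\rho}{\nabla u_\xi}$ is Lipschitz. By the Cauchy-Schwarz inequality and Lemma \ref{Green}, for $s\le1$,
$$s\fint_{B_s(x)}|\Delta\ip{\nabla\rho}{\nabla u_\xi}|\lesssim\sqrt{D_sH_s(\xi)}+D_s\sqrt{A_s(\xi)}.$$
For $s\ge r$, the right side is at most $C(s/r)^{3/8}$ times its value at $r$. So Lemma \ref{Decay} shows that, after normalization, $Zu_\xi$ is within $O(E(\xi))$ of an affine function of $u$ in $L^1(B_L)$. We may take this function to be the $L^2(B_1)$-projection of $Zu_\xi$ onto the affine functions of $u$, because the projection is bounded on $L^1$. Write it as $c(\xi)+u_\xi+u_{T\xi}$. Then $T$ is linear and $|T|\lesssim1$.

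Harmonicity gives $\int\varphi'(\bar\rho)Zu_\xi=0$. By (\ref{mean}) and (\ref{cone}), $\int\varphi'(\bar\rho)u=O(D)$. Hence $c(\xi)=O(E(\xi))$.

\emph{Proof of (\ref{Euler}.2).} Let $\psi(\tau)=s^{2-n}\varphi(\tau/s^2)$, with $s\lesssim1$ fixed. Write $\equiv$ for equality up to $C(s)|\zeta|E(\xi)$. By (\ref{Colding}),
$$\Delta\psi(\bar\rho)=(n\psi'+2\bar\rho\psi'')q/q_r,$$
and likewise with $\psi'$ in place of $\psi$. By (\ref{cone}), the factor $q/q_r$ may be dropped in the integrals below. Put $\chi=(n-2)\psi'+2\tau\psi''$, so that $\chi'=n\psi''+2\tau\psi'''$. Then
$$\int a(\zeta,\xi)\chi(\bar\rho)=-\int u_\zeta\,Zu_\xi\,\chi'(\bar\rho)\equiv-\int u_\zeta u_{\xi+T\xi}\,\Delta(\psi'(\bar\rho))=-2\int a(\zeta,\xi+T\xi)\psi'(\bar\rho).$$
Add $2\int a(\zeta,\xi)\psi'(\bar\rho)$ to both sides. The left side becomes $\int a(\zeta,\xi)\Delta\psi(\bar\rho)$, up to the allowed error. Bochner's formula then gives
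$$\int\psi(\bar\rho)\beta(u_\zeta,u_\xi)\equiv-\int\psi'(\bar\rho)a(\zeta,T\xi).$$
The number $c_s=-\int\psi'(\bar\rho)$ lies in $[C^{-1},C]$, with $C$ independent of $s$. By (\ref{osc}),
\begin{equation}\label{Poh}
\Big|\int\psi(\bar\rho)\beta(u_\zeta,u_\xi)-c_s\ip\zeta{T\xi}\Big|\le C(s)\Big(\sqrt{H(\zeta)H(T\xi)}+|\zeta|E(\xi)\Big).
\end{equation}
For $s=1$ this yields
$$|\ip\zeta{T\xi}|\lesssim\sqrt{H(\zeta)}\big(\sqrt{H(\xi)}+\Psi|T\xi|\big)+|\zeta|E(\xi).$$
Taking $\zeta=T\xi$ bounds $|T\xi|$. Taking the supremum over unit $\xi$ then bounds $|T^*\zeta|$.

\emph{Proof of (\ref{Euler}.3).} Take $\zeta=\xi$ in (\ref{Poh}). The integral lies between $C^{-1}\bar S_{s/C}(\xi)$ and $C\bar S_{Cs}(\xi)$. By (\ref{Euler}.2), the right side is at most $C(s)(\Psi H(\xi)+|\xi|E(\xi))$. Since $\ip\xi{T\xi}$ does not depend on $s$, we can compare different values of $s$. We obtain $K=K(n)$ with the following property, stated without normalization and with $x,\xi$ suppressed. For each $\kappa\in(0,1)$, if $\delta$ is small and $r\le r_1(n,\kappa)$, then
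$$\Sigma:=\sup_{\kappa r\le s\le r}S_s\le KS_{\kappa r}+\kappa^{1/2}H_r+C(\kappa)D_rA_r.$$
Put $Y_r=(H_r-3KS_r)_+$, and suppose $3K\kappa^{1/2}\le1/4$. Then $H_r\le Y_r+3K\Sigma$, so
$$\tfrac34\Sigma\le KS_{\kappa r}+\kappa^{1/2}Y_r+C(\kappa)D_rA_r.$$
By the definition of $H$, we have $H_{\kappa r}\le\kappa^{1/2}H_r+2\Sigma\le\kappa^{1/2}Y_r+\frac94\Sigma$. Therefore
$$Y_{\kappa r}\le4\kappa^{1/2}Y_r+C(\kappa)D_rA_r.$$
Also $D_rA_r\le C\kappa^{-1/3}D_{\kappa r}A_{\kappa r}$. So for a suitable $\kappa=\kappa(n)$, the ratio $y_r=Y_r/(D_rA_r)$ satisfies $y_{\kappa r}\le\frac12y_r+C$. It is bounded by $C(n)$ on $[\kappa r_1,r_1]$, hence for all $r\le r_1$.
\end{proof}

\section{Correcting the averaged Gram matrix}

We now work on the image of a chart. For $z\in u(B_9(o))$ and $0<t\le r_0^2$, we define a positive definite matrix $P=P(z,t)$ by
\begin{equation}\label{fixed}
\int_{B_{20}(o)}\phi\big(t^{-1/2}P^{-1/2}(z-u)\big)\,(a-P)\,d\vol_g=0.
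\end{equation}
Thus $P$ is the mean of $a$ over the ellipsoid that $P$ itself determines. The equation is natural under affine changes of $u$. We view $\gamma_t=P^{-1}$ as a Riemannian metric on $u(B_9(o))$.

\begin{lemma}\label{Gram}
Equation (\ref{fixed}) has a unique solution between $\frac12A_{\sqrt t}(u^{-1}z)$ and $2A_{\sqrt t}(u^{-1}z)$. It is smooth, and $u^*\gamma_t\to g$ locally uniformly as $t\to0$. Normalize at $(x,r)$. For $|z|\le2$, $\frac14\le t\le4$, and any derivative $\partial^m$ in $(z,t)$ of order $\ge0$,
$$|\partial^m(\gamma-I)(\xi)|\lesssim H(\xi),\qquad|\partial^m\partial_\xi\gamma|\lesssim\sqrt{H(\xi)}.$$
Here $\partial_\xi$ is the derivative in $z$ in the direction $\xi$.
\end{lemma}

\begin{proof}
Normalize, and let $P$ range over $\frac13I\le P\le3I$. The weight in (\ref{fixed}) is supported in a fixed ball $B_L$, and its mass is comparable to $1$. By (\ref{Chart}.3), the weighted mean of $a$, as a function of $P$, is $\Psi$-close in $C^1$ to the constant $I$. So it has a unique fixed point, and $|P-I|\le\Psi$. If $F(z,t,P)$ denotes the left side of (\ref{fixed}), then $\partial_PF$ has bounded inverse at the fixed point. Hence $P$ is smooth, with bounded derivatives. Being a mean of $a$ over a shrinking set, it tends to $a\circ u^{-1}$ as $t\to0$.

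We have $P-I=\int k(z,t,\cdot)(a-I)$, where all $(z,t)$-derivatives of the normalized weight $k$ are bounded. So (\ref{osc}) gives the first estimate for $P$.

Next, $\partial_\xi P=-(\partial_PF)^{-1}\partial_\xi F$. The function $\partial_\xi F$ and its derivatives are bounded combinations of integrals
$$\int(\partial_\xi\Theta)(u),\qquad\int(\partial_\xi\Theta)(u)\,a^{ij},$$
where $\Theta$ is compactly supported and bounded in $C^1$. Put $w=(a-I)\xi$, so that $\|w\|_{L^1(B_L)}\lesssim\sqrt{H(\xi)}$ by (\ref{osc}). We have
\begin{gather*}
(\partial_\xi\Theta)(u)=\ip{\nabla u_\xi}{\nabla(\Theta\circ u)}-(\partial_w\Theta)(u),\\
\ip{\nabla u_\xi}{\nabla a^{ij}}=\ip{\nabla u^i}{\nabla w^j}+\ip{\nabla u^j}{\nabla w^i}-2\nabla^2u_\xi(\nabla u^i,\nabla u^j).
\end{gather*}
Integrating by parts and using $\Delta u=0$, we see that both integrals are $O(\sqrt{H(\xi)})$. This is the second estimate for $P$.

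The estimates pass to $\gamma$, because $\gamma-I=-(P-I)+(P-I)\gamma(P-I)$ and $\partial_\xi\gamma=-\gamma(\partial_\xi P)\gamma$.
\end{proof}

\begin{proposition}\label{Correction}
There are vector fields $X_t$ on $u(B_8(o))$, $0<t\le r_0^2$, smooth in $(z,t)$ on each interval $(4^{-j-1}r_0^2,4^{-j}r_0^2]$, with the following property. Let $x\in B_7(o)$, and normalize at $(x,\sqrt t)$. For $|z|\le1$ we have $|X|+|\partial X|\le\Psi$ and
$$|t\partial_t\gamma+\cL_X\gamma|(z)+|X|^2(z)\lesssim D_{\sqrt t}(x)+H(z).$$
\end{proposition}

\begin{proof}
Let $r=2^{-j}r_0$ and $\sqrt t\in(r/2,r]$. Choose a maximal $r$-separated set $\{x_l\}\subset B_9(o)$. Choose $y_l\in B_{4r}(x_l)$ with $D_r(y_l)\le2\inf_{B_{4r}(x_l)}D_r$. On $u(B_8(o))$ take a partition of unity $\{\chi_l\}$ subordinate to the ellipsoids
$$\{z:|A_r(x_l)^{-1/2}(z-u(x_l))|<2r\}.$$
These have bounded overlap, and we may assume that the $\chi_l$ have bounded derivatives after normalization.

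Let $\nabla$ be the connection of $\gamma_t$, and $\Gamma$ its Christoffel symbol in linear coordinates. Put
$$w_0=z-\sum_l\chi_l(z)u(y_l),\qquad w=w_0-\tfrac12\Gamma(w_0,w_0),\qquad K=-\tfrac12t\partial_t\gamma.$$
Define $X$ by its dual one-form:
$$X^\flat=2K(w,\cdot)-\tfrac12\,d\big(K(w,w)\big).$$

Normalize at $(x,\sqrt t)$ and fix $|z|\le1$. Put $\cD=D_{\sqrt t}(x)+H(z)$. Call a vector $\xi$ \emph{negligible} if $H(\xi)\lesssim\cD$. Vectors of length $O(\sqrt\cD)$ are negligible.

If $z$ lies in the $l$-th ellipsoid, then $x\in B_{4r}(x_l)$. So $D_r(y_l)\le2D_r(x)$, and $u(y_l)$ is negligible by (\ref{TwoPoint}.2). Hence $w_0$ is negligible. So are all values of $\Theta_0=\partial w_0-I=-\sum_l u(y_l)\,d\chi_l$ and of its derivatives.

By Lemma \ref{Gram} and polarization,
\begin{equation}\label{Gamma}
|\partial^m\Gamma(\xi,\cdot)|\lesssim\sqrt{H(\xi)},\qquad|(\nabla^mK)(\xi,\zeta)|\lesssim\sqrt{H(\xi)H(\zeta)}.
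\end{equation}
For $\Theta e=\nabla_ew-e$ we compute
$$\Theta e=\Theta_0e-\Gamma(\Theta_0e,w_0)-\tfrac12(\partial_e\Gamma)(w_0,w_0)-\tfrac12\Gamma(e,\Gamma(w_0,w_0)).$$
In each of the last three terms, and in their first derivatives, some factor $\partial^m\Gamma$ has a negligible argument. By (\ref{Gamma}), these terms and derivatives are $O(\sqrt\cD)$. Hence $w$, $\Theta e$ and $(\nabla_e\Theta)e$ are negligible for unit $e$.

Differentiating $X^\flat$ gives the identity
\begin{equation}\label{key}
\begin{split}
(\nabla_eX^\flat)(e)=K(e,e)&-K(\Theta e,\Theta e)-2(\nabla_eK)(w,\Theta e)\\
&-K(w,(\nabla_e\Theta)e)-\tfrac12(\nabla^2_{e,e}K)(w,w).
\end{split}
\end{equation}
Every term after $K(e,e)$ has two negligible arguments, so it is $O(\cD)$ by (\ref{Gamma}). Thus $\cL_X\gamma=2K+O(\cD)$.

Every term of $X^\flat$ has the argument $w$, so $|X|\lesssim\sqrt\cD$. Finally $|X|+|\partial X|\le\Psi$, because $H\le\Psi I$.
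\end{proof}

\section{Gluing the corrections to a global isotopy}

In each chart define, on $B_6(o)$,
$$\hat g_t=\hat u_t^*\gamma_t,\qquad V=-(d\hat u_t)^{-1}t\partial_t\hat u_t,\qquad Y=V+(d\hat u_t)^{-1}(X_t\circ\hat u_t).$$
Then
\begin{equation}\label{pull}
t\partial_t\hat g+\cL_Y\hat g=\hat u^*(t\partial_t\gamma+\cL_X\gamma).
\end{equation}
In this section, estimates at time $t$ are stated after rescaling lengths by $t^{-1/2}$, and we use the connection of $g(t)$. By (\ref{moll}) and Section 4, $\hat g_t$ is $\Psi$-close to $g(t)$ and has bounded derivatives, and $Y$ is bounded in $C^1$.

Choose a maximal $1$-separated set $\{p_\alpha\}\subset M$, and a chart at each $p_\alpha$. A \emph{sheet} over $p\in M$ is a pair $\sigma=(\alpha,x)$ with $x\in B_5(o_\alpha)$ and $\pi(x)=p$. Each sheet gives germs $\hat g^\sigma,V^\sigma,Y^\sigma$ at $p$.

\begin{lemma}\label{Compare}
For sheets $\sigma,\sigma'$ over $p$, the differences $\hat g^\sigma-\hat g^{\sigma'}$ and $V^\sigma-V^{\sigma'}$, and all their derivatives in space and time, are $O(t^{1/4})$ at $(p,t)$.
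\end{lemma}

\begin{proof}
Put $r=\sqrt t$. By Lemma \ref{Sheets}, we may regard the second coordinate map $u'$ as a bounded harmonic map on $B_1(x)$. Lemma \ref{Decay} and the gradient estimate give an affine map $\ell$ with
$$|u'-\ell\circ u|+r|\nabla(u'-\ell\circ u)|\lesssim r^{7/4}\quad\text{on }B_{Lr}(x).$$
Normalize $u'$ at $(x,r)$. By (\ref{slow}), the error becomes $O(r^{3/4-\Psi})=O(r^{1/2})$ in $C^1(B_L)$. In particular $\ell$ is invertible.

The objects $\hat g$ and $V$ do not change when $u$ is replaced by $\ell\circ u$. By (\ref{moll}), $\hat u'$ and $\ell\circ\hat u$ differ by $O(r^{1/2})$ with all derivatives. So do the corresponding solutions of (\ref{fixed}), because $\partial_PF$ has bounded inverse.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Smoothing}]
\emph{Step 1: averaging over the sheets.} Let $n_\alpha$ be the number of lifts of $p_\alpha$ in $B_1(o_\alpha)$. Give the sheet $\sigma=(\alpha,x)$ the mass $m_\sigma=1/n_\alpha$.

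Over any $p$, the sheets with $x\in B_2(o_\alpha)$ have total mass at least $1$, since $p$ is within distance $1$ of some $p_\alpha$. The total mass of all sheets over $p$ is at most $C$. Indeed, boundedly many $\alpha$ occur. For each of them, the number of sheets is at most the number of lifts of $p_\alpha$ in $B_{10}(o_\alpha)$. These lifts are covered by boundedly many unit balls centered at lifts, and each such ball contains $n_\alpha$ of them.

Take a $1$-Lipschitz function equal to $1$ on $B_2(o_\alpha)$ and to $0$ outside $B_3(o_\alpha)$. Multiply it by $1/n_\alpha$, and divide by the sum of these functions over all sheets. Then apply $\cM_t$. We obtain smooth weights $\lambda_\sigma$, supported in $B_{7/2}(o_\alpha)$, with
$$\sum_\sigma\lambda_\sigma=1,\qquad0\le\lambda_\sigma\lesssim m_\sigma.$$
Their rescaled derivatives of positive order are $O(\sqrt t\,m_\sigma)$. On $M$ define
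$$\hat g_t=\sum_\sigma\lambda_\sigma\hat g^\sigma_t,\qquad Y_t=\sum_\sigma\lambda_\sigma Y^\sigma_t.$$
To make these invariant, we include all translates of the charts by isometries of $g$. Each sum over $\sigma$ then includes an integral against the Haar probability measure. This changes none of the estimates.

The metric $\hat g_t$ is $\Psi$-close to $g(t)$ and has bounded derivatives. So, without rescaling,
$$|\nabla^j\Rm(\hat g_t)|\lesssim t^{-1-j/2}.$$
As $t\to0$, we have $\hat u_t\to u$ in $C^1$, and so $\hat g_t\to g$ uniformly. By Lemma \ref{Compare}, $\hat g-\hat g^\sigma=O(t^{1/4})$ in $C^1$. With (\ref{pull}) and the bound on $d\lambda_\sigma$, this gives
\begin{equation}\label{global}
|t\partial_t\hat g+\cL_Y\hat g|\lesssim t^{1/4}+\sum_\sigma\lambda_\sigma\,|t\partial_t\gamma^\sigma+\cL_{X^\sigma}\gamma^\sigma|\circ\hat u^\sigma.
\end{equation}

\emph{Step 2: trajectories.} Fix $r\le r_0$ and $0<\tau<r^2$. Let $\Phi_t$, $\tau\le t\le r^2$, be the diffeomorphisms of $M$ with $t\partial_t\Phi_t=Y_t\circ\Phi_t$ and $\Phi_\tau=\mathrm{id}$.

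Fix $p\in M$. For each sheet $\sigma=(\alpha,x_\sigma)$ over $p$ with $x_\sigma\in B_4(o_\alpha)$, lift $\Phi_t(p)$ to a path $x_\sigma(t)$ starting at $x_\sigma$. Put $z_\sigma(t)=\hat u^\sigma_t(x_\sigma(t))$, and
$$\vartheta(t)=\sup_\sigma\ t^{-1/2}\big|A_{\sqrt t}(x_\sigma)^{-1/2}(z_\sigma(t)-u(x_\sigma))\big|.$$
Since $g$ is smooth and $\phi$ is radial, $\vartheta(\tau)\to0$ as $\tau\to0$, uniformly in $p$.

As long as $\vartheta\le1$, we have $d(x_\sigma(t),x_\sigma)\lesssim\sqrt t$. By Lemma \ref{Sheets}, every sheet over $\Phi_t(p)$ of non-zero weight is then one of the $x_\sigma(t)$. Let $s(t)=\sum_\sigma\lambda_\sigma|X^\sigma|(z_\sigma(t))\le\Psi$. We have
$$t\dot z_\sigma=d\hat u^\sigma(Y-V^\sigma),$$
and by Lemma \ref{Compare} its normalized length is $O(t^{1/4}+s(t))$. Integrate, and use (\ref{slow}) to change the normalization:
\begin{equation}\label{drift}
\vartheta(t)\lesssim\Big(\frac\tau t\Big)^{1/4}\vartheta(\tau)+\int_\tau^t\Big(\frac{t'}t\Big)^{1/4}\big(t'^{1/4}+s(t')\big)\frac{dt'}{t'}.
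\end{equation}
For small $\tau$ the right side is at most $\Psi$. By continuity, $\vartheta<1$ on all of $[\tau,r^2]$.

Put $\bar D(t)=\sum_\sigma m_\sigma D_{\sqrt t}(x_\sigma)\ge t^{1/8}$. The points $x_\sigma$ here do not depend on $t$, so (\ref{TwoPoint}.1) gives
$$\int_0^{r^2}\bar D\,\frac{dt}t\lesssim\delta+r^{1/4}.$$
Apply Proposition \ref{Correction} with $x=x_\sigma$ and $z=z_\sigma(t)$. Together with (\ref{global}), it gives
\begin{equation}\label{along}
s(t)^2+|t\partial_t\hat g+\cL_Y\hat g|(\Phi_t(p))\lesssim\bar D(t)+\Psi\vartheta(t)^2.
\end{equation}
By (\ref{drift}), Young's convolution inequality and (\ref{along}),
$$\int_\tau^{r^2}\vartheta^2\,\frac{dt}t\lesssim\vartheta(\tau)^2+\delta+r^{1/4}+\Psi\int_\tau^{r^2}\vartheta^2\,\frac{dt}t.$$
The last term is absorbed. So, for small $\tau$ and all $p$,
$$\int_\tau^{r^2}|t\partial_t\hat g+\cL_Y\hat g|(\Phi_t(p))\,\frac{dt}t\lesssim\delta+r^{1/4}.$$

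\emph{Step 3: conclusion.} We have $t\partial_t(\Phi_t^*\hat g_t)=\Phi_t^*(t\partial_t\hat g+\cL_Y\hat g)$. Hence $g_r=\Phi_{r^2}^*\hat g_{r^2}$ is within a factor $e^{C(\delta+r^{1/4})}$ of $\hat g_\tau$. For small $\tau$, the metric $\hat g_\tau$ is within a factor $e^\delta$ of $g$. The curvature bounds and the invariance of $g_r$ are those of $\hat g_{r^2}$. This proves the theorem for $n\ge3$.

The case $n=1$ is trivial. For $n=2$, apply the theorem to $M\times S^1$, which satisfies (\ref{hyp}) with $C\delta$ in place of $\delta$. The resulting metric is $S^1$-invariant, and we take the quotient metric on $M$. The Killing field has length comparable to $1$, so its derivatives are bounded at scale $r$ by the Killing equation. O'Neill's formula then gives the curvature bounds.
\end{proof}

\section{The fibration theorem and applications}

\subsection{Proof of Theorem \ref{Main}}

It suffices to treat sequences $M_i$, $N_i$ with Borel $\delta_i$-GHAs $h_i:M_i\to N_i$ and $\delta_i\to0$.

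Let $x_i\in M_i$. By \cite[Lemma 2.2 and the proof of Lemma 2.1]{Hu} (see also \cite[Lemma 2.1]{HKRX}), every limit of the local covers $\widetilde{B_1(x_i)}$ has tangent cone $\R^n$ at its base point. Volume convergence and the Bishop-Gromov inequality then give
$$\rho_i^{-n}\inf_{x\in M_i}\widetilde{\vol}(B_{\rho_i}(x))\to\omega_n\qquad\text{whenever }\rho_i\to0.$$
Take $\rho_i=\delta_i^{1/4}$, and apply Theorem \ref{Smoothing} to $\rho_i^{-1}M_i$ and $\rho_i^{-1}N_i$ with $r=\delta_i^{1/4}$. We obtain metrics on $M_i$ and $N_i$ within a factor $1+o(1)$ of the given ones, whose curvature and its derivatives are bounded at scale $\delta_i^{1/2}$. Properties (\ref{Main}.2) and (\ref{Main}.3) are stable under such a change of metrics.

Rescale lengths in the new metrics by $\delta_i^{-3/4}$. Now the curvatures and all their derivatives tend to $0$, and $\inj_{N_i}\to\infty$. On balls of any fixed radius, $h_i$ is an $o(1)$-GHA. Following \cite{CFG}, let $f_i(p)$ be the center of mass of the image of $\phi(\zeta)\,d\zeta$ under $h_i\circ\exp_p:T_pM_i\to N_i$.

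For any $p_i\in M_i$, the pull-back metrics on $T_{p_i}M_i$ converge smoothly to $\R^n$. Since geodesics lift, the maps $h_i\circ\exp_{p_i}$ subconverge uniformly on compact sets to a submetry $\R^n\to\R^k$. Such a submetry is an orthogonal projection. The averaging kernels converge smoothly, so $f_i\circ\exp_{p_i}$ converges smoothly to this projection.

Thus $f_i$ is an $o(1)$-Riemannian submersion, its higher derivatives tend to $0$, and $d(f_i,h_i)\to0$. It is a fiber bundle, because $M_i$ is compact. This proves (\ref{Main}.1) and (\ref{Main}.2).

If $f_i(p)=f_i(p')$, then $p'=\exp_p\zeta$ with $|\zeta|=o(1)$. Near $0$, the level set of $f_i\circ\exp_p$ through $0$ is an almost flat disc containing $\zeta$. So the fibers are connected and their intrinsic diameters tend to $0$. For a bundle with these curvature, derivative and diameter bounds, the fibers are infra-nilmanifolds (\cite{Gr}, \cite{Ru}) and the structure group reduces to the affine group (\cite[Section 3]{CFG}). This proves (\ref{Main}.3).\qed

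\subsection{Proof of Corollary \ref{Singular}}

It suffices to argue along a subsequence of any given subsequence. Let $M_i'$ be $M_i$ with the metric given by Theorem \ref{Smoothing} for $r=\delta^4$. We may assume that $M_i'\to X'$.

We use the singular fibration theorem for bounded sectional curvature (\cite{Fu2}, \cite{CFG}; see the statement in \cite[Theorem 1.4]{HKRX}). It gives singular fibrations $f_i':M_i'\to X'$ with infra-nil fibers, which are $o(1)$-GHAs and are $e^{o(1)}$-Lipschitz and co-Lipschitz. Identify $M_i'$ approximately with $X'$ by $f_i'$. Then the identity maps $M_i'\to M_i$ subconverge to an $e^{C\delta}$-bi-Lipschitz homeomorphism $F:X'\to X$. Take $f_i=F\circ f_i'$.\qed

\subsection{Proof of Proposition \ref{Example}}

Let $N=\R^2/(10\mathbb Z)^2$, with coordinate $z$ near $0$. For $j\to\infty$ put $\sigma=e^{-j}$, $\eta=j^{-3}$ and $s=(|z|^2+\sigma^2)^{1/2}$. On $|z|\le1$ let
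$$\ell=1-\eta\log s,\qquad\psi=-\Lambda\eta(\log s+j+1)^2,$$
where $\Lambda$ is a large constant. Cut off $\ell-1$ and $\psi$ on $1\le|z|\le2$, where they tend to $0$ in $C^2$. Let $M_j$ be $N\times S^1$ with the metric
$$e^{2\psi}|dz|^2+\sigma^4\ell^2d\theta^2.$$

On $|z|\le1$, Euclidean derivatives satisfy
$$\Delta\ell\le0,\qquad-\Delta\psi\ge2\Lambda\eta s^{-2},\qquad s(|\nabla\psi|+|\nabla\ell|)=o(1).$$
The Hessian of $\ell$ for $e^{2\psi}|dz|^2$ is $O(\eta s^{-2})$, with a constant independent of $\Lambda$ for large $j$. By the warped product formulas, $\Ric\ge0$ on this region if $\Lambda$ is large. Elsewhere the curvature tends to $0$. Since $\ell\to1$ and $\psi\to0$ uniformly, $M_j\to N$, and the universal covers are $(1+o(1))$-bi-Lipschitz to $\R^3$.

Suppose that, along a subsequence, the fibers of $f_j$ have bounded curvature. After composing with an isometry of $N$, the map $f_j$ is uniformly close to the projection, hence homotopic to it. By the homotopy sequence, each fiber is a circle that winds once around $S^1$.

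Take the fiber $(z,\theta)$ through a point with $z=z_0$, $|z_0|=\sigma$, parametrized periodically by arc length. Along it $|z|=o(1)$. With $w=\sigma^2\ell\dot\theta$, the curvature bound gives
$$\frac d{dt}(\ell w)=O(1),\qquad\ddot z=e^{-2\psi}w^2\,\nabla\ell/\ell+O(|\nabla\psi||\dot z|^2)+O(1).$$
Hence $\frac{d^2}{dt^2}|z|^2=2|\dot z|^2+o(1)$. If $|w|\le1/2$ somewhere, then $|\dot z|^2\ge1/2$ on an interval of definite length. This contradicts $|z|=o(1)$. So $|w|>1/2$, and the fiber has length $O(\sigma^2)$.

It follows that $|z-z_0|=O(\sigma^2)$ and $|\ddot z|=O(\sigma^{-1})$. Since $\dot z$ has mean zero, $|\dot z|=O(\sigma)$. Averaging the equation for $\ddot z$ over the fiber now gives $|\nabla\ell(z_0)|=O(1)$. But $|\nabla\ell(z_0)|=\eta/(2\sigma)\to\infty$, a contradiction.\qed

\end{document}
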